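\documentclass[12pt]{amsart}
\usepackage[scale=0.78]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fS}{\mathfrak S}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bl}{\bar\ell}
\DeclareMathOperator{\Hilb}{Hilb}
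\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}

\title[Verlinde and Segre formula with Procesi coefficients]{Verlinde and Segre formula with coefficients in Procesi bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The McKay correspondence attaches to a vector bundle $V$ on a smooth projective surface $S$ a vector bundle $V_{(n)}$ of rank $(\rk V)^n$ on the Hilbert scheme $\Hilb_nS$. We give a closed formula, valid on every surface, for the generating function of the Euler characteristics of $V_{(n)}\otimes W_{(n)}$ twisted by determinants and exterior powers of tautological classes. The refined Verlinde and Segre series of G\"ottsche and Mellit is the case $V=W=\CO_S$. When $p_g(S)=q(S)=0$, the formula gives all matrix coefficients of the operator of multiplication by these tautological classes on the cohomology of $\Hilb_nS$. We also show that all the universal series which occur are algebraic functions.
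\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Throughout, $S$ is a smooth complex projective surface and $\Hilb_nS$ is its Hilbert scheme of $n$ points. There are two standard ways to turn vector bundles on $S$ into vector bundles on $\Hilb_nS$.

(1) Tautological bundles.\\
Pulling back to the universal subscheme and pushing forward defines an additive map $K^0(S)\to K^0(\Hilb_nS)$, $\alpha\mapsto\alpha^{[n]}$. We put $E=\det\CO_S^{[n]}$ and $\Lambda_{-z}=\sum_i(-z)^i\Lambda^i$.

(2) Procesi bundles.\\
Let $X_n$ be the reduced fibre product of $\Hilb_nS$ and $S^n$ over the symmetric power, with projections $p:X_n\to\Hilb_nS$ and $\pi:X_n\to S^n$. By Haiman's theorem \cite{Hai} the map $p$ is flat of degree $n!$. So for a vector bundle $V$ on $S$ the sheaf
\[
V_{(n)}:=(p_*\pi^*V^{\boxtimes n})^{\fS_n}
\]
is a vector bundle of rank $(\rk V)^n$. For a line bundle $L$ this is the usual line bundle $L_{(n)}$. Unlike tautological bundles, these bundles are numerous enough to span: if $p_g(S)=q(S)=0$, their Chern characters span $H^*(\Hilb_nS,\BQ)$ (see Remark \ref{rem:span}).

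The study of Segre numbers of tautological bundles goes back to Lehn \cite{Lehn}, and that of the Verlinde numbers $\chi(L_{(n)}\otimes E^r)$ to Ellingsrud, G\"ottsche and Lehn \cite{EGL}. On $K$-trivial surfaces they were determined in \cite{MOP} and \cite{EGL}. G\"ottsche and Mellit \cite{GM} observed that both are specializations of
\begin{equation}\label{eq:GM}
I_{S,\alpha}(w,z)=\sum_{n\ge0}(-w)^n\chi\big(\Hilb_nS,\Lambda_{-z}\alpha^{[n]}\otimes E^{-1}\big).
\end{equation}
Their main theorem determines four of the five universal factors of this series, and so computes it when $K_S^2=0$. Their conjecture for the fifth factor was recently proved by Li, Liu and Shi \cite{LLS}. Series with several tautological classes were considered by Arbesfeld \cite{Arb}, who proved the rationality of each coefficient in the variables $z$.

These results concern one number attached to the class $\Lambda_{-z}\alpha^{[n]}\otimes E^{-1}$, its Euler characteristic. One would like to know the class itself, and also how it multiplies other classes. In cohomology, Lehn \cite{Lehn} found the total Chern class of $L^{[n]}$ for a line bundle $L$. For higher rank, Boissi\`ere and Nieper-Wisskirchen \cite{BN} proved that universal formulas exist and computed their first terms. In this paper we solve the $K$-theoretic problem, by computing the matrix coefficients between two arbitrary Procesi bundles. There is no condition on the surface or on the ranks.

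Let $V=\sum_ia_iV_i$ and $W=\sum_ib_iW_i$ be finite direct sums of nonzero vector bundles. The variables $a_i,b_i$ record the grading, so that $V_{(n)}$ is a homogeneous polynomial of degree $n$ in the $a_i$ whose coefficients are vector bundles. For $\alpha_0,\ldots,\alpha_l\in K^0(S)$ we put
\begin{equation}\label{eq:I}
I=\sum_{n\ge0}(-1)^n\chi\Big(\Hilb_nS,\ V_{(n)}\otimes W_{(n)}\otimes\det\alpha_0^{[n]}\otimes\bigotimes_{j=1}^l\Lambda_{-z_j}\alpha_j^{[n]}\otimes E^{-1}\Big).
\end{equation}
For $V=w\CO_S$, $W=\CO_S$, $\alpha_0=0$ and $l=1$ this is \eqref{eq:GM}. For $V_i=L$, $W=\CO_S$, $\alpha_0=(r+1)\CO_S$ and $l=0$ it encodes the character of $\fS_n$ on $\sum_i(-1)^iH^i(X_n,\pi^*L^{\boxtimes n}\otimes p^*E^r)$, of which the Verlinde number is the invariant part.

We express $I$ through a parametrized plane curve. Let $R=H^{\rm even}(S,\BQ)[[a,b,z]]$, with maximal ideal $\fm$. A \emph{Laurent series} in $y$ will mean an element of $\varprojlim(R/\fm^N)[y^{\pm1}]$, and $\oint$ denotes the residue of a differential. Put $\varphi_0(x)=x$ and $\varphi_j(x)=\log(1-z_je^x)$ for $j\ge1$, and
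\begin{equation}\label{eq:data}
\begin{gathered}
A(y)=\sum_i\log\ch\Lambda_{-a_iy}V_i,\qquad B(y)=\sum_i\log\ch\Lambda_{-b_i/y}W_i,\\
U(x)=\sum_{j=0}^l\sum_{d\ge0}\big(\ch(\alpha_j)\td(S)\big)_d\,\varphi_j^{(d)}(x).
\end{gathered}
\end{equation}
Here $(\ )_d$ is the component in $H^{2d}$ and $\varphi_j^{(d)}$ is the $d$-th derivative. Let $h\in x^2R[[x]]$ satisfy $h''=U$. For a Laurent series $f=\sum f_n\zeta^n$ in a variable $\zeta$ we write
\[
f_>=\sum_{n>0}f_n\zeta^n,\qquad f_<=\sum_{n<0}f_n\zeta^n,\qquad\|f\|^2=\sum_{n>0}nf_nf_{-n}.
\]
The curve is given by the equations
\begin{equation}\label{eq:curve}
\begin{gathered}
\bar y=\zeta e^{-U(x)_>},\qquad y=\bar y\,e^{U(x)},\\
x_>=A(y)_>,\qquad x_<=B(\bar y)_<,\qquad\oint x\,\frac{dy}y=0 .
\end{gathered}
\end{equation}
Since $A$ and $B$ vanish modulo $\fm$, iteration gives a unique solution $x=x(\zeta)$ which vanishes modulo $\fm$. Each of $\zeta,y,\bar y$ is a coordinate on the curve. We put $\theta=\log y$, $\bar\theta=\log\bar y$ and
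\[
x=\xi(y)=\sum_n\xi_ny^n,\qquad x=\bar\xi(\bar y)=\sum_n\bar\xi_n\bar y^n,\qquad N_d=\sum_{n>0}n^d(\xi_n\xi_{-n}+\bar\xi_n\bar\xi_{-n}).
\]

Now regard $x,y$ as independent coordinates on a plane, with $\bar y=ye^{-U(x)}$. Expand
\[
\ell=\log\big(1-e^{\xi(y)-x}\big),\qquad\bl=\log\big(1-e^{\bar\xi(\bar y)-x}\big)
\]
in powers of $\xi$ and $\bar\xi$. Up to the summand $\log x$ they lie in $\varprojlim(R/\fm^N)((x))[y^{\pm1}]$. For a function $f$ on the plane let $f=f_++f_0+f_-$ be its decomposition into positive, zero and negative powers of $y$. With the subscripts $x$ and $\theta$ denoting derivatives, put
\[
\la f\ra=f|_{x^{-1}y^0},\qquad\{f,g\}=f_xg_\theta-f_\theta g_x,\qquad\la f_1,f_2,f_3\ra=\la f_1\{f_2,f_3\}\ra.
\]
The difference $g=\ell-\bl$ has no pole in $x$ (see \eqref{eq:gdot}), so we can restrict to the curve:
\[
\kappa=(g_++g_-)|_{x=\xi}=\log\big(1-U'(\xi)\xi_\theta\big),\qquad\rho=(g_+-g_-)|_{x=\xi},\qquad Q=\oint\frac{\kappa}{\xi_\theta}\,d\xi_\theta .
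\]
The quotient in $Q$ makes sense because $\kappa$ is divisible by $\xi_\theta$. Our main result is as follows.

\begin{thm}\label{thm:main}
For every smooth projective surface $S$ and all $V$, $W$, $\alpha_0,\ldots,\alpha_l$ we have
\[
I=\exp\int_S\big(F_0+K_SF_1+K_S^2F_2+c_2(S)F_3\big),
\]
where
\begin{align*}
F_0&=-\tfrac12N_{-1}+\oint\big(\tfrac12xh'(x)-h(x)\big)d\theta,\\
F_1&=-\tfrac12\la\ell_+\bl_-\ra,\\
F_2&=\tfrac16\la\ell_+,\ \ell_0-g_++g_-,\ \bl_-\ra-\tfrac18\|\rho\|^2+\tfrac1{24}\Big(N_1+Q+\oint\rho\,d\kappa\Big),\\
F_3&=-\tfrac1{24}\big(N_1+Q+\|\kappa\|^2+\|U(x)\|^2\big).
\end{align*}
\end{thm}

Once the ranks are fixed, the integral is a linear combination of the Chern numbers of $S$ and of the $V_i,W_i,\alpha_j$. We write it out in Proposition \ref{prop:expanded}. The exponentials of its coefficients are the \emph{universal series} of $I$. They only involve the curve obtained by discarding the cohomology classes of positive degree, and this curve is rational. This leads to the following.

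\begin{cor}\label{cor:alg}
For every choice of ranks, all universal series of $I$ are algebraic functions of the variables $a_i,b_i,z_j$.
\end{cor}

The next case is the closest to \eqref{eq:GM}.

\begin{cor}\label{cor:explicit}
Let $V$ be a vector bundle of rank $m\ge1$ and let $\alpha\in K^0(S)$ have rank $k\in\BZ$. Then
\begin{multline*}
\sum_{n\ge0}(-w)^n\chi\big(\Hilb_nS,V_{(n)}\otimes\Lambda_{-z}\alpha^{[n]}\otimes E^{-1}\big)
=C_1^{\chi(\alpha)}\,C_2^{\chi(V)}\,C_3^{-\frac12\chi(\alpha^\vee\otimes\alpha)}\,C_4^{-\frac12\chi(V^\vee\otimes V)}\\
\cdot(1-u)^{-c_1(\alpha)c_1(V)}\,C_5^{\frac12\chi(\CO_S)}\,C_6^{c_1(\alpha)K_S}\,C_7^{c_1(V)K_S}\,C_8^{K_S^2},
\end{multline*}
where
\begin{gather*}
w=\frac{u(1-u)^{k-1}}{v(1-v)^{k-1}},\qquad z=\frac v{(1-u)^{m(k-1)}},\\
C_1=\frac{1-z}{(1-v)(1-u)^m},\quad C_2=\frac{1-u/v}{1-u},\quad C_3=\frac{1-v-mu}{(1-v)(1-u)^m},\quad C_4=\frac{1-ku}{(1-u)^k},\\
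C_5=\frac{(1-u)^{mk}(1-ku)(1-v-mu)}{(1-v)\big(1-u+(m-1)(k-1)u\big)-m(k-1)^2uv},
\end{gather*}
and $C_6,C_7,C_8$ are algebraic functions, which are read off from Proposition \ref{prop:expanded}.
\end{cor}

For $V=\CO_S$ these formulas reduce to the change of variables and to the series $G_0,G_1,G_2$ of \cite[Thm.~1.1]{GM}. That change of variables was found by computer experiments. Here it comes from the positions of the zeros of $e^x$ and $y$ on the curve.

{\bf Strategy of the proof.}
As in \cite{GM}, we reduce to toric surfaces and thus to a sum $\Omega$ over partitions, whose logarithm we need to second order at $q=t=1$. The reduction requires a separate argument, because \cite{EGL} does not cover Procesi bundles. We then replace $U$ by $\tau U$ and derive a differential equation in $\tau$ from the Macdonald operators. At leading order it is the Hamilton--Jacobi equation of the Hopf equation $\partial_\tau\xi=-U(\xi)\xi_\theta$. The main point is that its first and second order corrections can be integrated in closed form along the characteristics.

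Several ingredients come from other work. The link between Macdonald operators and Toeplitz matrices is a form of the Lax operator of Nazarov and Sklyanin \cite{NS}. Moll \cite{Moll} applied Wiener--Hopf factorization to the analogous operator for Jack polynomials. For the link between Schur functions and the Hopf hierarchy see \cite{Dub}. When $qt=1$, the sum $\Omega$ is a tau function for weighted double Hurwitz numbers, $F_0$ and $F_3$ correspond to its parts of genus $0$ and $1$, and \eqref{eq:curve} is a form of its known spectral curve \cite{BCCG,BDKS}. That specialization does not see the canonical class, which enters through $F_1$ and $F_2$. The term $\|\rho\|^2$ in $F_2$ is analogous to the Polyakov term in the free energy of $\beta$-ensembles \cite{Che}.

\section{Partition functions}

\subsection{Notation}
Put $q=e^{\eps_1}$, $t=e^{\eps_2}$, $s=\eps_1+\eps_2$, $\hbar=\eps_1\eps_2$ and
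\begin{equation}\label{eq:mu}
\mu(n)=\frac{(q^n-1)(t^n-1)}{n^2\hbar},\qquad\frac1{\mu(n)}=1-\frac n2s+\frac{n^2}{12}(s^2+\hbar)+\cdots.
\end{equation}
For a box in column $i\ge0$ and row $j\ge0$ of a partition $\lambda$ let $x_\square=i\eps_1+j\eps_2$. For a power series $f(x)$ put
\[
O_\lambda(f)=\sum_{\square\in\lambda}\big((e^{\eps_1\partial_x}-1)(e^{\eps_2\partial_x}-1)f\big)(x_\square)=\hbar\sum_{\square\in\lambda}\big(\mu(\partial_x)f''\big)(x_\square).
\]
Except when we specialize to \eqref{eq:data}, the series
\[
A=\sum_{n>0}A_ny^n,\qquad B=\sum_{n>0}B_ny^{-n},\qquad U=h''=\sum_{n\ge0}U_nx^n
\]
have indeterminate coefficients. Then $R$ is the ring of power series in $U_0$ and the $A_n,B_n$ over the polynomial ring in the remaining variables, and $\fm$ consists of the series without constant term. We write $\partial_n=\partial/\partial A_n$. Let $\CA,\CB$ be the alphabets with power sums $-nA_n$ and $-nB_n$. With $\wt H_\lambda$ the modified Macdonald polynomial, and $a,l$ the arm and leg length of a box, our partition function is
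\[
\Omega=\sum_\lambda\frac{\wt H_\lambda[\CA]\,\wt H_\lambda[\CB]}{\mathsf N_\lambda}\,e^{O_\lambda(h)/\hbar},\qquad\mathsf N_\lambda=\prod_{\square\in\lambda}(q^{a+1}-t^l)(q^a-t^{l+1}).
\]

\subsection{Macdonald polynomials}
We use the following known facts. For (M1) and (M2) see \cite{GHT} and \cite[Section 2]{GM}.
\begin{enumerate}
\item[(M1)] Exchanging $q$ and $t$ in $\wt H_\lambda$ transposes $\lambda$. For $qt=1$ the polynomial $\wt H_\lambda[\CA]$ is a multiple of the Schur function $s_\lambda[\CA/(1-q)]$. We have $\wt H_\lambda[1-z]=\prod_\square(1-ze^{x_\square})$.
\item[(M2)] (Cauchy identity.) For $U=0$ we have $\hbar\log\Omega=-\sum_nA_nB_n/(n\mu(n))$.
\item[(M3)] (Mellit \cite{Mel}.) For any number of alphabets $\CA_i$, the coefficients of the series $(1-q)(1-t)\log\sum_\lambda\mathsf N_\lambda^{-1}\prod_i\wt H_\lambda[\CA_i]$ are regular at $q=t=1$.
\item[(M4)] (Macdonald operators in free field form \cite{Shi,FHHSY}; for the determinant see \cite{Kos}.) Put
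\[
D(y_1,\ldots,y_r)=\exp\Big(\sum_iA(y_i)\Big)\exp\Big(-\hbar\sum_{i,n}n\mu(n)y_i^{-n}\partial_n\Big).
\]
Expand $\frac1{r!}\det\big(\frac1{1-ty_j/y_i}\big)_{i,j}$ in powers of $t$, multiply by $D(y_1,\ldots,y_r)$ and take the constant term in the $y_i$. The resulting operator has coefficients rational in $q,t$, and acts on $\wt H_\lambda[\CA]$ by the scalar $e_r(q^{\lambda_1},tq^{\lambda_2},t^2q^{\lambda_3},\ldots)$.
\end{enumerate}
The references for (M4) use the Macdonald polynomials $P_\lambda$. To translate, recall that $\wt H_\lambda[\CA]$ is a multiple of $P_\lambda[\CA/(t-1);q,t^{-1}]$.

\subsection{The logarithm}
\begin{lem}\label{lem:regular}
The series $F=\hbar\log\Omega$ is a power series in $s$ and $\hbar$.
\end{lem}
\begin{proof}
The last factor in $\Omega$ is $\prod_\square e^{\wt U(x_\square)}$ with $\wt U=\mu(\partial_x)U$. The constant term of $\wt U$ only rescales $\CA$, so assume it is zero, and treat the other coefficients as variables. The coefficient in $F$ of a monomial in the $A_n,B_n$ is a power series in $\eps_1,\eps_2$, with coefficients polynomial in these variables, divided by a product of linear forms in $\eps_1,\eps_2$. By (M1) and (M3) the division is exact whenever
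\[
\wt U=\sum_i\log\frac{1-c_ie^x}{1-c_i}=-\sum_{n>0}\frac{(e^x-1)^n}n\sum_i\Big(\frac{c_i}{1-c_i}\Big)^n
\]
for finitely many complex numbers $c_i\ne1$. The jets of these series are Zariski dense, so the division is always exact. Finally $F$ is symmetric in $\eps_1,\eps_2$ by (M1).
\end{proof}

From now on we \emph{define} $F_0,\ldots,F_3$ by
\[
F=F_0+sF_1+s^2F_2+\hbar F_3+(\text{terms of degree}\ge3\text{ in }\eps_1,\eps_2).
\]
In Section \ref{sec:det} we show that they are given by the formulas of Theorem \ref{thm:main}.

For a function $\phi_\lambda$ of partitions, let $\BE\phi$ be obtained by inserting $\phi_\lambda$ into the sum $\Omega$ and dividing by $\Omega$. Regarding $F$ as a function of $h$, we have
\begin{equation}\label{eq:mult}
\BE\exp\Big(\sum_ic_iO(f_i)\Big)=\exp\frac{F(h+\hbar\sum_ic_if_i)-F(h)}\hbar .
\end{equation}
Hence $\BE O(f)$ is the derivative of $F$ in the direction $f$. Moreover, on polynomials in the $O(f)$ the map $\BE$ has no poles and is multiplicative modulo $\hbar$.

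\section{Localization formulas}

\subsection{Universality}
Write each $\alpha_j$ as a difference of two vector bundles, and fix the ranks of all bundles. In this section $S$ may be disconnected.

\begin{lem}\label{lem:universal}
Each coefficient of $\log I$ is a universal linear combination of the Chern numbers of $S$ and the bundles.
\end{lem}
\begin{proof}
The series $I$ is multiplicative under disjoint unions. A polynomial which is additive on a semigroup agrees there with its linear part. So it suffices to show that the coefficients of $I$ are universal polynomials in the Chern numbers.

By a \emph{natural sheaf} we mean a rule which assigns to each complex surface $M$, equipped with holomorphic bundles of the given ranks, an $\fS_n$-equivariant coherent sheaf $\CF$ on $M^n$. We require functorial isomorphisms for open embeddings of surfaces with bundles, depending holomorphically on parameters. Kernels and cokernels of natural maps are natural. The space $X_n$ and the bundles in \eqref{eq:I} are constructed locally on $S$, so the higher direct images under $\pi$ of the pullbacks of these bundles are natural sheaves. As $(p_*\CO_{X_n})^{\fS_n}=\CO$, it is enough to prove that $\chi(S^n,\CF)^{\fS_n}$ is a universal polynomial for each natural sheaf $\CF$.

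Any finite subset of $M$ has a neighbourhood which is a disjoint union of balls with trivial bundles. Hence the support of $\CF$ is a union of partial diagonals. Let $\Delta\cong M^k$ be one of maximal dimension, $\Gamma\subset\fS_n$ its stabilizer, and $\Delta^\circ\subset\Delta$ the complement of the smaller diagonals. For the same reason $\CF|_{\Delta^\circ}$ is locally free. Its fibre $T$ carries an action of $\Gamma$, and of the $k$-tuples $\phi$ of germs of automorphisms of $(\BC^2,0)$ with its trivial bundles.

Let $\delta_c$ be the simultaneous dilation by $c$. The family $\delta_c^{-1}\phi\delta_c$ extends holomorphically to $c=0$, and its value there is the linear part of $\phi$. Thus $\phi$ is block triangular for the weight decomposition of $T$ under the $\delta_c$, with the same diagonal blocks as its linear part. So an extreme weight space is a nonzero $\Gamma$-equivariant quotient of $T$ on which the $\phi$ act through their linear parts, that is, through a product of general linear groups. This quotient defines a natural $\Gamma$-equivariant vector bundle $\CT$ on all of $\Delta$. It is a sum of external products of tensor bundles formed from $T_M$ and the given bundles. By the K\"unneth formula and Riemann--Roch, the trace of each element of $\Gamma$ on $\chi(S^k,\CT)$ is a universal polynomial.

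Since $\Delta\setminus\Delta^\circ$ has codimension $2$, the surjection $\CF|_{\Delta^\circ}\to\CT|_{\Delta^\circ}$ extends to $\Delta$ by Hartogs' theorem. We get a natural map $\CF\to\mathrm{Ind}_\Gamma^{\fS_n}\CT$. Its cokernel has support of smaller dimension. For its kernel, the sum of the generic lengths along the diagonals of dimension $2k$ is smaller than for $\CF$. We conclude by induction on the dimension of the support and on this sum.
\end{proof}

\subsection{Toric surfaces}
\begin{prop}\label{prop:local}
With the substitution \eqref{eq:data} we have
\[
\log I=\int_S\big(F_0+K_SF_1+K_S^2F_2+c_2(S)F_3\big).
\]
\end{prop}
\begin{proof}
Both sides are linear in the Chern numbers. So it is enough to consider sums of line bundles on $\BP^2$ and $\BP^1\times\BP^1$, which we linearize for the torus action. At a fixed point of $S$ let $q,t$ be the cotangent characters. Then $K_S$ and $c_2(S)$ restrict to $s$ and $\hbar$.

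At the monomial ideal $\lambda$ the bundle $\CO^{[n]}$ has character $\sum_\square e^{x_\square}$, and $\Lambda_{-1}$ of the cotangent space has character $(-1)^n\mathsf N_\lambda\prod_\square e^{-x_\square}$. By \cite{Hai} the fibre of $p_*\CO_{X_n}$ has Frobenius character $\wt H_\lambda$. So $V_{(n)}$ and $W_{(n)}$ have characters $\wt H_\lambda[\CA]$ and $\wt H_\lambda[\CB]$, where $\CA,\CB$ are the characters of the fibres of $V,W$. The tautological classes contribute $\prod_\square e^{\wt U(x_\square)}$ with $\wt U=\sum_{j,d}\ch_d(\alpha_j)\varphi_j^{(d)}$. As $\mu(\partial_x)^{-1}=\sum_d\td_d(S)\partial_x^d$, we have $\wt U=\mu(\partial_x)U$ for the equivariant version of the series $U$ in \eqref{eq:data}.

Thus the equivariant lift of $I$ is the product over the fixed points of $S$ of the corresponding specializations of $\Omega$. Its logarithm is $\sum F/\hbar$. By Lemma \ref{lem:regular} and localization on $S$ this is the equivariant integral of $F$ over $S$. Now pass to the nonequivariant limit.
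\end{proof}

\begin{rem}\label{rem:span}
If all $\alpha_j$ vanish, Proposition \ref{prop:local} and (M2) give
\[
I=\exp\Big(-\sum_{n>0}\frac1n\chi\Big(\sum_ia_i^nV_i\otimes\sum_ib_i^nW_i\Big)\Big).
\]
Let $e$ be the rank of the Euler pairing on $K^0(S)$. With sufficiently many $V_i,W_i$, the formula shows that the Euler pairing between the coefficients of $V_{(n)}$ and of $W_{(n)}\otimes E^{-1}$ has rank $\prod_{k>0}(1-w^k)^{-e}|_{w^n}$. If $p_g=q=0$, this is the dimension of $H^*(\Hilb_nS,\BQ)$ by \cite{Got}. So the Chern characters of these coefficients span the cohomology, and $I$ determines the operator of multiplication by $\ch(\det\alpha_0^{[n]}\otimes\bigotimes_j\Lambda_{-z_j}\alpha_j^{[n]})$. Here, and in the introduction, spanning refers to the graded summands of the bundles $V_{(n)}$.
\end{rem}

\section{The constraints}

\subsection{Residues in the plane}
Call a function on the plane \emph{regular} if it has no pole in $x$. Under the sign $\oint$, a regular function is understood to be restricted to $x=\xi(y)$. By integration by parts $\la f_1,f_2,f_3\ra$ is alternating. Its last two entries may contain $\log x$, as they only occur differentiated.

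In the next lemma $\xi$ is any Laurent series without constant term which vanishes modulo $\fm$. For a Laurent series $\eta(y)$ let $\ell^\eta=-\eta/(e^{x-\xi}-1)$ be the derivative of $\ell$ when $\xi$ varies in the direction $\eta$.

\begin{lem}\label{lem:rules}
\begin{enumerate}
\item For regular $f,f_1,f_2$ we have
\[
\la f\ra=0,\qquad\la f\ell^\eta\ra=-\oint f\eta\,d\theta,\qquad\la f_1,f_2,\ell\ra=-\oint f_1\,df_2 .
\]
\item We have
\begin{gather*}
\la\ell^\eta_+\ell_-\ra=-\sum_{n>0}\eta_n\xi_{-n},\qquad\la\ell_+\ell^\eta_-\ra=-\sum_{n>0}\xi_n\eta_{-n},\\
\la\ell^\eta_\pm,\ell_+,\ell_-\ra=0,\qquad\la\ell^\eta_+,\ell_0,\ell_-\ra=-\sum_{n>0}n\eta_n\xi_{-n}.
\end{gather*}
These formulas also hold with $\ell_\pm,\xi$ in place of $\ell^\eta_\pm,\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is Cauchy's formula at the simple pole $x=\xi$. For (2) put $X=e^x$. The coefficients of $\ell_\pm$, $\ell_\pm^\eta$, $\partial_x\ell_\pm$ and $\partial_x\ell_0$ are rational functions of $X$ which vanish at $\infty$ and have no pole except $X=1$. At $X=0$ these four series take the values $\xi_\pm$, $\eta_\pm$, $0$ and $-1$. For a rational function $\phi$ of this kind the residue theorem gives $\res_{x=0}\phi\,dx=-\phi|_{X=0}$.
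\end{proof}

The substitution $y\mapsto ye^{-U(x)}$ preserves $\la\ \ra$, $\{\ ,\ \}$ and the decomposition $f=f_++f_0+f_-$. So the lemma applies equally to $\bl$, $\bar\xi$, $\bar\theta$.

\subsection{The derivatives of $F$}
We now express the derivatives of $F$ with respect to $h$ through its derivatives with respect to $A$. Put
\[
\Xi(y)=A(y)-\sum_{n>0}n\mu(n)\,\partial_nF\,y^{-n},\qquad\CV(y)=\sum_{m,n>0}mn\,\partial_m\partial_nF_0\,y^{-m-n}.
\]
For a power series $f(x)$ and $\ell=\log(1-e^{\xi-x})$ define
\[
H_1^f(\xi)=-\tfrac12\la f',\ell_+,\ell_-\ra,\qquad
H_2^f(\xi)=\tfrac16\la\{f',\ell_+\},\ell,\ell_-\ra-\tfrac16\la\{f',\ell_-\},\ell_+,\ell_-\ra.
\]

\begin{prop}\label{prop:constraint}
For $f\in xR[[x]]$ we have, modulo terms of degree $\ge3$ in $\eps_1,\eps_2$,
\[
\BE O(f)=sH_1^f(\Xi)+s^2H_2^f(\Xi)+\oint\Big(-f(\Xi)+\frac{s^2-\hbar}{24}(f'-f''')(\Xi)\,\Xi_{\theta\theta}-\frac\hbar2f''(\Xi)\,\CV\Big)d\theta .
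\]
\end{prop}

Both sides are power series in $s$ and $\hbar$, and $s\hbar$ has degree $3$. So we may treat the cases $\hbar=0$ and $s=0$ separately.

\begin{proof}[Proof for $\hbar=0$]
Let $q=1$ and $t=e^s$. By Lemma \ref{lem:regular}, $\Omega^{-1}D(y_1,\ldots,y_r)\Omega$ specializes to $\prod_ie^{\Xi(y_i)}$. So (M4) and the Fredholm expansion give
\[
\BE\prod_{i\ge1}\big(1-ct^{i-1}q^{\lambda_i}\big)\Big|_{q=1}=\det M(c),\qquad M(c)=\big(\delta_{jk}-c\,t^{(j+k)/2}\,e^\Xi|_{y^{k-j}}\big)_{j,k\ge0}.
\]
This is an identity of power series in $c$, in which geometric series in $t$ are summed to rational functions. Deleting the first row and column of $M(c)$ gives $M(tc)$. Also $(1-t^n)\sum_i(t^{i-1}q^{\lambda_i})^n=1-O_\lambda(e^{nx})$. Cramer's rule and the multiplicativity of $\BE$ therefore give
\begin{equation}\label{eq:cramer}
\sum_{n>0}\frac{c^n}n\big(1-\BE O(e^{nx})\big)=\log\big(M(c)^{-1}\big)_{00}.
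\end{equation}

Put $c=e^{-x}$ and consider the Moyal product
\[
\phi(x)y^m\star\psi(x)y^n=\phi(x+\tfrac{ns}2)\,\psi(x-\tfrac{ms}2)\,y^{m+n},
\]
whose commutator is $s\{\ ,\ \}+O(s^3)$. The rule $\sum\phi_m(x)y^m\mapsto\big(\phi_{k-j}(x-\frac{j+k}2s)\big)_{j,k\in\BZ}$ turns $\star$ into the matrix product, and $M$ is the corner $j,k\ge0$ of the matrix of $P=1-e^{\Xi-x}$. By successive approximation modulo the powers of $\fm$ we can write $P=P_+\star Y(x)\star P_-$, where $P_+-1$ has only positive and $P_--1$ only negative powers of $y$. This is a factorization into an upper triangular, a diagonal and a lower triangular matrix, so it restricts to the corner. Hence $(M^{-1})_{00}=1/Y$.

Apply $c\,\partial_c$ to \eqref{eq:cramer}. The coefficient of each monomial in the $A_n,B_n$ becomes a rational function of $c$, which we re-expand in powers of $s$ and $x$. By Cauchy's formula, $O_\lambda(f)$ is the residue of $f(x)$ times the re-expansion of the rational function $\sum_nc^nO_\lambda(e^{nx})$. As $f(0)=0$, we obtain
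\begin{equation}\label{eq:resY}
\BE O(f)=-\res_{x=0}f\,d\log Y .
\end{equation}

We compute $\log Y$ from the $\star$-logarithm of $P$. The term $\log x$ causes no difficulty: in each positive order in $s$ the formulas below are universal identities in which it only occurs differentiated. For a function $G$ and a Laurent series $\phi(y)$ we have
\[
G_\star(x-\phi)=G(x-\phi)-\tfrac{s^2}{24}\phi_{\theta\theta}\,G'''(x-\phi)+O(s^3),
\]
as one checks by induction for powers. In particular $e^{\Xi-x}=\exp_\star(\phi-x)+O(s^3)$ with $\phi=\Xi-\frac{s^2}{24}\Xi_{\theta\theta}$. With $\ell=\log P$, a second application gives
\begin{equation}\label{eq:starlog}
\log_\star P=\ell+\tfrac{s^2}{24}\Xi_{\theta\theta}(\ell_x-\ell_{xxx})+O(s^3).
\end{equation}
On the other hand let $w=w_++w_0+w_-$, where $w_\pm=\log_\star P_\pm$ and $w_0=\log Y$. The Campbell--Hausdorff formula reads $\log_\star P=w+\frac s2\beta(w)+s^2\gamma(w)+O(s^3)$, with
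\begin{align*}
\beta(w)&=\{w_+,w_0\}+\{w_+,w_-\}+\{w_0,w_-\},\\
\gamma(w)&=\tfrac1{12}\sum_{i\ne j}\{w_i,\{w_i,w_j\}\}+\tfrac16\{w_+,\{w_0,w_-\}\}+\tfrac16\{w_-,\{w_0,w_+\}\}.
\end{align*}
Solving for $w$, with $\beta=\beta(\ell)$ and $\gamma=\gamma(\ell)$, we find
\[
\log Y=\Big(\log_\star P-\tfrac s2\{\ell_+,\ell_-\}+\tfrac{s^2}4\{\beta_+,\ell_-\}+\tfrac{s^2}4\{\ell_+,\beta_-\}-s^2\gamma\Big)_0+O(s^3).
\]
Insert this in \eqref{eq:resY}. By \eqref{eq:starlog} the first term gives the integral in the proposition, and the second gives $sH_1^f$. For the others put $\nu_\pm=\{f',\ell_\pm\}=f''\partial_\theta\ell_\pm$ and
\[
T_1=\la\nu_+-\nu_-,\ell_+,\ell_-\ra,\qquad T_2=\la\nu_+,\ell_0,\ell_-\ra=\la\nu_-,\ell_0,\ell_+\ra.
\]
Integrating by parts and dropping the terms without $y^0$, their coefficient of $s^2$ is
\[
\tfrac14\la(\nu_+-\nu_-)\beta\ra-\la f'\gamma\ra=\tfrac14(T_1+2T_2)-\big(\tfrac1{12}T_1+\tfrac13T_2\big)=\tfrac16(T_1+T_2)=H_2^f.\qedhere
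\]
\end{proof}

\begin{proof}[Proof for $s=0$]
Let $\eps_1=-\eps_2=\eps$, so that $\hbar=-\eps^2$. By continuity we may assume $f=e^{mx}-1$ with $m$ a positive integer. Use (M4) for $r=1$ with $(q^m,q^{-m})$ in place of $(q,t)$, and with the alphabet $\CA(1-q^m)/(1-q)$. By (M1) the eigenfunctions do not change. After rescaling $y$, we see that the constant term of
\[
\exp\Big(\sum_nc_nA_ny^n\Big)\exp\Big(-\hbar\sum_nc_nn\mu(n)y^{-n}\partial_n\Big),\qquad c_n=\frac{\sinh(mn\eps/2)}{\sinh(n\eps/2)},
\]
acts on $\wt H_\lambda[\CA]$ by $1-O_\lambda(f)$. Apply this operator to $\Omega=e^{F/\hbar}$ and use Taylor's formula. Since $c_n=m-\frac\hbar{24}(m^3-m)n^2+O(\hbar^2)$, we get
\[
1-\BE O(f)=\oint e^{m\Xi}\Big(1-\frac\hbar{24}(m^3-m)\Xi_{\theta\theta}+\frac\hbar2m^2\CV\Big)d\theta+O(\hbar^2).\qedhere
\]
\end{proof}

\section{Determination of $F_0$, $F_1$, $F_2$, $F_3$}\label{sec:det}

\subsection{The characteristics}
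Replace $h$ by $\tau h$. Then $\partial_\tau F=\BE O(h)$, and we write $H_i=H_i^h$. For the moment let $\xi=A-\sum n\,\partial_nF_0\,y^{-n}$ denote the leading term of $\Xi$. Proposition \ref{prop:constraint} gives the Hamilton--Jacobi equation $\partial_\tau F_0=-\oint h(\xi)d\theta$. Put
\[
\eta=-U(\xi)\xi_\theta=\sum_n\eta_ny^n .
\]
Keep $B$ fixed and let $A$ move according to $dA_n/d\tau=\eta_n$. Applying $\partial_n$ to the Hamilton--Jacobi equation shows that also $d\xi_{-n}/d\tau=\eta_{-n}$. So $\xi$ solves the Hopf equation $\partial_\tau\xi=-U(\xi)\xi_\theta$. If $\bar\xi$ is its value at $\tau=0$, then $\bar\xi_-=B$ by (M2), and
\begin{equation}\label{eq:hopf}
\xi\big(\bar ye^{\tau U(\bar\xi(\bar y))}\big)=\bar\xi(\bar y).
\end{equation}
The map $\bar\xi_+\mapsto\xi_+$ defined by \eqref{eq:hopf} is the identity modulo $\fm^2$, so it is invertible. Hence $\xi,\bar\xi$ is the unique pair of series without constant terms which satisfies \eqref{eq:hopf}, $\xi_+=A$ and $\bar\xi_-=B$. In \eqref{eq:curve}, the series in negative powers of $y$ are the series in negative powers of $\zeta$, and likewise for positive powers of $\bar y$. So the solution of \eqref{eq:curve} for $\tau U$ gives such a pair, and our notation agrees with that of the introduction.

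A dot will denote the derivative along this flow. For functions on the plane it is taken at fixed $x,\bar y$, and for functions on the curve at fixed $\bar y$. In these coordinates $\bl$ and the curve $x=\bar\xi(\bar y)$ do not move. We have $g=0$ at $\tau=0$, and
\begin{equation}\label{eq:gdot}
\dot g=\dot\ell=\ell^\eta+\{h',\ell\}=\frac{U(\xi)-U(x)}{e^{x-\xi}-1}\,\xi_\theta .
\end{equation}
This is regular and is a derivative with respect to $\theta$. So $g$ is regular and $g_0=0$. Restricting to the curve and using $\theta=\bar\theta+\tau U(x)$, we get
\begin{equation}\label{eq:kappa}
\dot\kappa=-U'(\xi)\xi_\theta,\qquad\kappa=\log\frac{d\bar\theta}{d\theta}=\log\big(1-\tau U'(\xi)\xi_\theta\big).
\end{equation}
Finally, the chain rule gives the equation which we will integrate:
\begin{equation}\label{eq:transport}
\dot F=\BE O(h)-\sum_{n>0}\frac{\eta_n\,\Xi_{-n}}{n\mu(n)} .
\end{equation}
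The series $\Xi-\xi$ has only negative powers of $y$. By the definition of $\eta$, the leading part $-\oint h(\Xi)d\theta-\sum\eta_n\Xi_{-n}/n$ of the right hand side is \emph{stationary} in the $\Xi_{-n}$ at $\Xi=\xi$.

By (M2) and \eqref{eq:mu}, the values of $F_0,\ldots,F_3$ at $\tau=0$ are
\[
-\sum\frac{A_nB_n}n,\qquad\frac12\sum A_nB_n,\qquad-\frac1{12}\sum nA_nB_n,\qquad-\frac1{12}\sum nA_nB_n .
\]
By Lemma \ref{lem:rules}(2) these agree with the formulas of Theorem \ref{thm:main}. So it remains to compare derivatives.

\subsection{Determining $F_0$ and $F_1$}
We have
\[
\sum_{n>0}\frac{\eta_n\xi_{-n}}n=\frac12\dot N_{-1}+\frac12\sum_{n\ne0}\frac{\eta_n\xi_{-n}}n=\frac12\dot N_{-1}-\frac12\oint xh'(x)\,d\theta .
\]
For any power series $\phi$ the residue $\oint\phi(x)d\theta=\oint\phi(x)d\bar\theta$ is independent of $\tau$. So the leading term of \eqref{eq:transport} integrates to the formula for $F_0$.

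By stationarity, the coefficient of $s$ in \eqref{eq:transport} is $\dot F_1=H_1(\xi)+\frac12\sum_{n>0}\eta_n\xi_{-n}$. By \eqref{eq:gdot} we have $H_1=-\frac12\la(\dot g_+-\ell^\eta_+)\ell_-\ra$. Lemma \ref{lem:rules} now gives
\[
\dot F_1=-\tfrac12\la\dot g_+\ell_-\ra=-\tfrac12\la\dot\ell_+\bl_-\ra,
\]
because $\dot g_+g_-$ is regular. This proves the formula for $F_1$.

\subsection{Variations}
In the next lemma $\tau$ is absorbed into $h$. To a variation $\delta$ of $A,B,h$ we attach the following functions on the curve:
\[
J_A=\sum_n\frac{\delta A_n}ny^n,\qquad J_B=\sum_n\frac{\delta B_n}n\bar y^{-n},\qquad J_U=\delta h'(x),\qquad J=J_A+J_B+J_U .
\]

\begin{lem}\label{lem:var}
We have $\delta\xi\,d\theta=d(J_A-J_<)$ and $\delta\bar\xi\,d\bar\theta=d(J_>-J_B)$. Furthermore
\begin{align*}
\delta F_0&=-\oint\big(xJ_A\,d\theta+xJ_B\,d\bar\theta+\delta h(x)\,d\theta\big),\\
\delta^2F_0&=-\|J\|^2+\oint\big(J_A\,dJ_B+J_A\,dJ_U+J_U\,dJ_B\big),\\
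2\,\delta F_1&=\la\ell_+,J_U,\bl_-\ra+\oint\big(x\,d(J_A-J_B)+g_-\,d(J_<-J_A)+g_+\,d(J_>-J_B)\big).
\end{align*}
\end{lem}
\begin{proof}
Varying \eqref{eq:hopf} and using \eqref{eq:kappa} gives $\delta\xi\,d\theta+dJ_U=\delta\bar\xi\,d\bar\theta$. This says that $dJ=\delta\bar\xi_+\,d\bar\theta-\delta\xi_-\,d\theta$. The first summand is the differential of a series in positive powers of $\zeta$, and the second of a series in negative powers. This proves the first claim.

We know that $\partial_nF_0=-\xi_{-n}/n$. Exchanging $A_n$ and $B_n$ preserves $\Omega$ and exchanges $\xi(y)$ and $\bar\xi(1/y)$, so $\partial F_0/\partial B_n=-\bar\xi_n/n$. Together with Proposition \ref{prop:constraint} this gives $\delta F_0$. Varying once more gives
\[
\delta^2F_0=-\oint(J_A+J_U)\,d(J_A-J_<)-\oint J_B\,d(J_>-J_B),
\]
which is the stated expression because $\oint J\,dJ_<=-\|J\|^2$. Finally, at fixed $x,y$ the variations of $\ell$ and $\bl$ are $\ell^{\delta\xi}$ and $\bl^{\delta\bar\xi}-\{J_U,\bl\}$. Hence
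\[
2\,\delta F_1=-\la\ell_+^{\delta\xi}(\ell_--g_-)\ra-\la(\bl_++g_+)\bl_-^{\delta\bar\xi}\ra+\la\ell_+,J_U,\bl_-\ra,
\]
and we apply Lemma \ref{lem:rules}.
\end{proof}

Put $\sigma=\log\zeta$. By \eqref{eq:curve}, $d\bar\theta/d\sigma-1$ has only positive and $d\theta/d\sigma-1$ only negative powers of $\zeta$. So
\begin{equation}\label{eq:sigma}
\kappa_<=\log\sigma_\theta,\qquad\partial_\theta\big(\tau U(x)\big)_<=1-\sigma_\theta .
\end{equation}

\begin{lem}\label{lem:XiV}
We have $\Xi=\xi+\frac s2\partial_\theta\rho_<$ modulo terms of degree $\ge2$, and
\[
-12\,\CV=2\partial_\theta^2\kappa_<-(\partial_\theta\kappa_<)^2+1-\sigma_\theta^2 .
\]
\end{lem}
\begin{proof}
Vary only $A$. Then Lemma \ref{lem:var} gives
\[
2\,\delta F_1=\oint(x\,dJ+\rho\,dJ_>)=\oint(\xi_-+\rho_<)\,\delta A\,d\theta .
\]
So $\sum_n\partial_nF_1\,y^{-n}=\frac12(\xi_-+\rho_<)$. The first claim follows, as $\mu(n)=1+ns/2+\cdots$.

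For $\delta A=y^m$ the lemma gives $\sum_n\partial_m\partial_nF_0\,y^{-n}=-(y^m)_</m$. By the usual generating function of the Faber polynomials (the parts of the $y^m$ of nonnegative degree in $\zeta$), this means
\[
\sum_{m,n}\partial_m\partial_nF_0\,y_1^{-m}y_2^{-n}=-\log\frac{\zeta(y_1)-\zeta(y_2)}{y_1-y_2}+\text{const}.
\]
Differentiate in both variables and put $y_1=y_2$. We find that $-6\CV$ is $y^2$ times the Schwarzian derivative of $\zeta$ with respect to $y$. By the chain rule this is the Schwarzian derivative of $\sigma$ with respect to $\theta$, plus $\frac12(1-\sigma_\theta^2)$. Now use \eqref{eq:sigma}.
\end{proof}

The coordinate $\zeta$ depends on $\tau$, and therefore so does the quadratic form $\|\ \|^2$.

\begin{lem}\label{lem:norm}
For a function $f$ on the curve, depending on $\tau$, we have
\[
2\oint\dot f\,df_<-\oint U(x)(\partial_\theta f_<)^2d\theta=\oint\dot f\,df-\frac d{d\tau}\|f\|^2 .
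\]
\end{lem}
\begin{proof}
Let $\phi$ and $\psi$ be the derivatives of $f_>$ and $f_<$ along the flow. As $f_>$ is a series in positive powers of $\bar y$, so is $\phi$. As $f_<$ is a series in negative powers of $y$ and $\dot\theta=U(x)$, so is $\psi-U(x)\partial_\theta f_<$. Hence
\[
\oint\dot f\,df_<=\oint\phi\,df_<+\oint U(x)(\partial_\theta f_<)^2d\theta,\qquad\oint\dot f\,df_>=\oint\psi\,df_> .
\]
Substitute these into $\frac d{d\tau}\|f\|^2=\oint\psi\,df_>-\oint\phi\,df_<$.
\end{proof}

\subsection{Determining $F_3$}
The following expression occurs in both $\dot F_2$ and $\dot F_3$:
\[
\Lambda=\frac1{12}\sum_{n>0}n\eta_n\xi_{-n}+\frac1{24}\oint(h'-h''')(\xi)\,\xi_{\theta\theta}\,d\theta .
\]
We have $2\sum_{n>0}n\eta_n\xi_{-n}=\dot N_1-\oint\eta\,\xi_\theta\,d\theta=\dot N_1-\oint h'(\xi)\xi_{\theta\theta}\,d\theta$. By \eqref{eq:kappa} this gives $24\Lambda=\dot N_1+\oint\dot\kappa\,d\log\xi_\theta$. Now $d\log\xi_\theta-d\kappa=d\log(dx/d\bar\theta)$ is independent of $\tau$, and $Q=\oint\kappa\,(d\log\xi_\theta-d\kappa)$. Therefore
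\begin{equation}\label{eq:Lambda}
24\Lambda=\dot N_1+\dot Q+\oint\dot\kappa\,d\kappa .
\end{equation}

By stationarity and \eqref{eq:mu}, the coefficient of $\hbar$ in \eqref{eq:transport} is
\[
\dot F_3=-\Lambda-\frac12\oint U(x)\CV\,d\theta .
\]
Apply Lemma \ref{lem:norm} to $f=\kappa$ and to $f=\tau U(x)$. With \eqref{eq:kappa} and \eqref{eq:sigma} we get
\begin{align*}
\oint U(x)\big(2\partial_\theta^2\kappa_<-(\partial_\theta\kappa_<)^2\big)d\theta&=\oint\dot\kappa\,d\kappa-\frac d{d\tau}\|\kappa\|^2,\\
\oint U(x)(1-\sigma_\theta^2)\,d\theta&=-\frac d{d\tau}\|\tau U(x)\|^2 .
\end{align*}
So Lemma \ref{lem:XiV} and \eqref{eq:Lambda} give $24\dot F_3=-\frac d{d\tau}\big(N_1+Q+\|\kappa\|^2+\|\tau U(x)\|^2\big)$, as required.

\subsection{Determining $F_2$}
Let $\omega=\frac12\partial_\theta\rho_<$ be the coefficient of $s$ in $\Xi$, and let $H_1^\omega$ be the derivative of $H_1$ at $\xi$ in the direction $\omega$. By stationarity, the coefficient of $s^2$ in \eqref{eq:transport} is
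\begin{equation}\label{eq:F2dot}
\dot F_2=\Big[H_1^\omega+\frac12\sum_{n>0}\eta_n\omega_{-n}-\frac12\oint U(x)\,\omega^2d\theta\Big]+\Big[H_2(\xi)-\frac16\sum_{n>0}n\eta_n\xi_{-n}\Big]+\Lambda .
\end{equation}

We begin with the first bracket. By \eqref{eq:gdot} and Lemma \ref{lem:rules}, and since $\omega_+=0$,
\[
H_1^\omega=-\tfrac12\la(\dot g_+-\ell_+^\eta)\ell_-^\omega\ra+\tfrac12\la(\dot g_--\ell_-^\eta)\ell_+^\omega\ra=\frac12\oint\dot\rho\,\omega\,d\theta-\frac12\sum_{n>0}\eta_n\omega_{-n}.
\]
Here $\la\ell^\eta_\pm\ell^\omega_\mp\ra=-\oint\eta_\pm\omega_\mp\,d\theta$, by the proof of part (2) of that lemma. So by Lemma \ref{lem:norm} the first bracket equals
\begin{equation}\label{eq:first}
\frac18\oint\dot\rho\,d\rho-\frac18\frac d{d\tau}\|\rho\|^2 .
\end{equation}

By \eqref{eq:gdot} and Lemma \ref{lem:rules}(2), six times the second bracket is
\[
\Psi=\la\dot g_+,\ell,\ell_-\ra-\la\dot g_-,\ell_+,\ell_-\ra .
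\]
Put $\Theta=\la\ell_+,\ell_0-g_++g_-,\bl_-\ra=\la\ell_+,\bl_++\ell_0+\ell_-,\bl_-\ra$. Since $\bl_\pm$ and $\ell_0$ do not move,
\[
\dot\Theta=\la\dot g_+,\ell-g_+,\bl_-\ra-\la\dot g_-,\ell_+,\bl_-\ra .
\]
Therefore
\[
\Psi-\dot\Theta=\la\dot g_+,\ell,g_-\ra+\la\dot g_+,g_+,\bl_-\ra-\la\dot g_-,\ell_+,g_-\ra .
\]
Counting powers of $y$, we may replace $\bl_-$ by $\bl$ in the second term and $\ell_+$ by $\ell$ in the third. Then Lemma \ref{lem:rules}(1) applies to all three terms. As $g_\pm=\frac12(\kappa\pm\rho)$ on the curve, we find
\begin{equation}\label{eq:second}
\begin{split}
\Psi-\dot\Theta&=\oint\big(\dot g_+\,dg_--\dot g_+\,dg_+-\dot g_-\,dg_-\big)\\
&=\frac14\frac d{d\tau}\oint\rho\,d\kappa-\frac14\oint\dot\kappa\,d\kappa-\frac34\oint\dot\rho\,d\rho .
\end{split}
\end{equation}
Substitute \eqref{eq:Lambda}, \eqref{eq:first} and \eqref{eq:second} into \eqref{eq:F2dot}. The terms $\oint\dot\rho\,d\rho$ and $\oint\dot\kappa\,d\kappa$ cancel, and we are left with
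\[
\dot F_2=\frac d{d\tau}\Big(\frac16\Theta-\frac18\|\rho\|^2+\frac1{24}\Big(N_1+Q+\oint\rho\,d\kappa\Big)\Big).
\]
Setting $\tau=1$ and applying Proposition \ref{prop:local} completes the proof of Theorem \ref{thm:main}.\qed

\section{The universal series}

\subsection{Expansion in Chern numbers}
Let $m_i,n_i,k_j$ be the ranks of $V_i,W_i,\alpha_j$. In this section the curve and all functions attached to it are those of the degree zero part of \eqref{eq:data},
\[
A=\sum_im_i\log(1-a_iy),\qquad B=\sum_in_i\log(1-b_i/y),\qquad U=\sum_jk_j\varphi_j .
\]

\begin{prop}\label{prop:expanded}
Put $J=J_A+J_B+J_U$, where
\begin{gather*}
J_A=\sum_ic_1(V_i)\log(1-a_iy),\qquad J_B=\sum_ic_1(W_i)\log(1-b_i/\bar y),\\
J_U=\sum_j\big(c_1(\alpha_j)-\tfrac12k_jK_S\big)\varphi_j(x).
\end{gather*}
Then, omitting $\int_S$ from the notation,
\begin{align*}
\log I={}&\sum_i\ch_2(V_i)\oint\log(1-a_iy)\,dx-\sum_i\ch_2(W_i)\oint\log(1-b_i/\bar y)\,dx\\
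&-\sum_j\chi(\alpha_j)\oint\big(\varphi_j(x)-\varphi_j(0)\big)d\theta-\frac12\|J\|^2+\frac12\oint\big(J_A\,dJ_B+J_A\,dJ_U+J_U\,dJ_B\big)\\
&+\frac{K_S}2\Big(\la\ell_+,J_U,\bl_-\ra+\oint\big(x\,d(J_A-J_B)+g_-\,d(J_<-J_A)+g_+\,d(J_>-J_B)\big)\Big)\\
&+K_S^2F_2+c_2(S)F_3 .
\end{align*}
\end{prop}
\begin{proof}
Regard the parts of \eqref{eq:data} in $H^2$ and $H^4$ as variations $\delta_1$ and $\delta_2$. By Taylor's formula the integrand of Theorem \ref{thm:main} has top component
\[
\delta_2F_0+\tfrac12\delta_1^2F_0+K_S\,\delta_1F_1+K_S^2F_2+c_2(S)F_3 .
\]
Now apply Lemma \ref{lem:var}, noting that $\delta_1^2F_0$ and $\delta_1F_1$ do not change when a constant is added to $J_U$.
\end{proof}

\subsection{Algebraicity}
\begin{proof}[Proof of Corollary \ref{cor:alg}]
We first show that the curve is rational. Since $y/\zeta$ is an invertible series in $\zeta^{-1}$, we can write $1-a_iy$ as $1-\gamma_i\zeta$ times such a series. Similarly $1-b_i/\bar y$ is $1-\beta_i/\zeta$ times an invertible series in $\zeta$. With $X=e^x$, the equations \eqref{eq:curve} become
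\begin{equation}\label{eq:rational}
\begin{gathered}
X=c\prod_i(1-\gamma_i\zeta)^{m_i}\prod_i(1-\beta_i/\zeta)^{n_i},\qquad y=\zeta\prod_jQ_j^{k_j},\qquad\bar y=\zeta\prod_jP_j^{-k_j},\\
\gamma_i=a_i\,\frac y\zeta\Big|_{\zeta=1/\gamma_i},\qquad\beta_i=b_i\,\frac\zeta{\bar y}\Big|_{\zeta=\beta_i},\qquad c=\prod_i\Big(\frac{(y/\zeta)|_{\zeta=\infty}}{(y/\zeta)|_{\zeta=1/\gamma_i}}\Big)^{m_i}.
\end{gathered}
\end{equation}
Here $e^{\varphi_j(x)}=P_jQ_j$ is the factorization of the Laurent polynomial $X$ or $1-z_jX$ into a polynomial $P_j$ in $\zeta$ with constant term $1$ and a polynomial $Q_j$ in $\zeta^{-1}$, both congruent to $1$ modulo $\fm$. The formula for $c$ expresses $\oint x\,d\theta=0$. This is a finite system of algebraic equations for the $\gamma_i,\beta_i$, for $c$ and for the coefficients of the $P_j,Q_j$. In this order of the unknowns its Jacobian at $a=b=z=0$ is triangular and invertible. So all unknowns are convergent algebraic power series.

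Give the variables small generic values. The residues are then integrals over $|\zeta|=1$, $|y|=1$ and $|x|=1$. We use the following form of Weil reciprocity. Let $f_1,f_2$ be meromorphic on a compact Riemann surface $\Sigma$ with boundary, without zeros or poles on $\partial\Sigma$, and let $\log f_1$ be single valued on $\partial\Sigma$. Then
\begin{equation}\label{eq:weil}
\exp\frac1{2\pi i}\int_{\partial\Sigma}\log f_1\,d\log f_2=\prod_{P\in\Sigma}(-1)^{v_P(f_1)v_P(f_2)}\Big(\frac{f_1^{v_P(f_2)}}{f_2^{v_P(f_1)}}\Big)(P).
\end{equation}
If $\Sigma$ is a domain in an algebraic curve, and the curve and the rational functions $f_1,f_2$ depend algebraically on the variables, then so does the right hand side. It is therefore enough to show that each coefficient in Proposition \ref{prop:expanded} is a rational linear combination of such integrals.

Let $D\subset\BP^1$ be the complement of $\{e^x:|x|<1\}$. As $X(\zeta)$ is close to $1$ on the unit circle, for $X\in D$ the equation $X(\zeta)=X$ has $\sum m_i$ roots $\zeta_r$ outside the unit circle and $\sum n_i$ roots $\zeta'_s$ inside. Put $y_r=y(\zeta_r)$ and $y'_s=y(\zeta'_s)$. The function $y$ is a coordinate on a neighbourhood of the outer disc, and $\bar y$ on a neighbourhood of the inner disc. Comparing zeros and poles of $e^\ell$ and $e^{\bl}$ on these discs gives
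\[
e^{\ell_+}=\prod_r(1-y/y_r),\qquad e^{\ell_0}=-X^{-1}\prod_ia_i^{m_i}\prod_ry_r,\qquad e^{\bl_-}=\prod_s(1-y'_s/y).
\]
The product $\CP$ of these three expressions is symmetric in all the roots, so it is a rational function of $X$ and $y$. We have $e^{g_-}=e^\ell/\CP$ and $e^{g_+}=\CP/e^{\bl}$. On the curve, l'H\^opital's rule gives
\[
e^{-g_-}=\CP_x,\qquad e^{g_+}=\CP_x+U'(x)\CP_\theta,
\]
and these are rational functions of $\zeta$.

If $f$ is small on the unit circle and $e^f$ is rational in $\zeta$, then so are $e^{f_>}$ and $e^{f_<}$. Also $\|f\|^2=\oint f\,df_>$, and $\xi_\theta$ is rational. Thus all terms in Proposition \ref{prop:expanded}, including those inside $F_2$ and $F_3$, have the required form with $\Sigma$ a disc in the $\zeta$-line, except for the terms $\la\ell_+,f,\bl_-\ra$ with $f$ one of $\varphi_j,\ell_0,g_+,g_-$. For $N_1$ we use here that $N_1=\oint x\,d(A(y)-B(\bar y))$.

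For the remaining terms, summing geometric series in the coefficient of $y^0$ gives
\[
\la\ell_+,f,\bl_-\ra=\frac1{2\pi i}\int_{|x|=1}\sum_{r,s}\log(1-y'_s/y_r)\;d\big(f_0(x)+f_+(x,y'_s)+f_-(x,y_r)\big).
\]
Let $\Sigma$ be the normalization of the finite cover of $D$ whose points are the pairs $(\zeta_r,\zeta'_s)$. Up to sign the expression above is an integral over $\partial\Sigma$. The functions $g_+(x,y'_s)$ and $g_-(x,y_r)$ are the values of $g_\pm$ at the points $\zeta'_s$ and $\zeta_r$ of the curve. So in each case the last bracket is the logarithm of an algebraic function meromorphic on $\Sigma$, and \eqref{eq:weil} applies.
\end{proof}

\subsection{Explicit expressions}
\begin{proof}[Proof of Corollary \ref{cor:explicit}]
Take $W=b_1\CO_S$ and $w=a_1b_1$. After rescaling $y$, $\bar y$ and $\zeta$ by constants we may assume $A=m\log(1-wy)$, $B=\log(1-1/y)$ and $\bar y(1)=1$. Then \eqref{eq:rational} reads
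\begin{gather*}
X=\frac{(1-1/\zeta)(1-\gamma\zeta)^m}{(1-\beta\gamma)^{mk}},\qquad y=\zeta\Big(\frac{1-\beta/\zeta}{1-\beta}\Big)^k,\qquad\bar y=\frac y{(1-zX)^k},\\
zX(\beta)=1,\qquad wy(1/\gamma)=1 .
\end{gather*}
The contour now separates $0,\beta,1$ from $1/\gamma,\infty$. Put $\beta=-v/(1-v)$ and $\beta\gamma=-u/(1-u)$. The last two equations become the stated change of variables, and $1-\gamma=C_2$. Write
\[
1-wy=(1-\gamma\zeta)\,r_1(\zeta),\qquad1-zX=(1-\beta/\zeta)\,r_2(\zeta),\qquad1-1/\bar y=(1-1/\zeta)\,r_3(\zeta).
\]
Then $r_1$ is invertible outside the contour, and $r_2,r_3$ are invertible inside. Direct computation gives
\begin{align*}
r_1(1/\gamma)&=\theta_\sigma(1/\gamma)=1-ku,&r_1(\infty)&=(1-u)^k,\\
r_2(\beta)&=-x_\sigma(\beta)=1-v-mu,&r_2(0)&=(1-v)(1-u)^m,\\
r_3(1)&=\bar\theta_\sigma(1),&r_3(0)&=(1-u)^{mk}.
\end{align*}
For $\phi=\log(1-wy)$ and $\psi=\log(1-zX)$ the residue theorem now gives
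\begin{gather*}
\|\phi\|^2=-\log C_4,\qquad\|\psi\|^2=-\log C_3,\\
\oint\phi\,dx=\log(C_2C_4^{-m}),\qquad\log(1-z)-\oint\psi\,d\theta=\log(C_1C_3^{-k}).
\end{gather*}
The coefficient of $c_1(V)c_1(\alpha)$ in Proposition \ref{prop:expanded} is $\oint\phi_>\,d\psi_<=\log(1-\beta\gamma)=-\log(1-u)$.

It remains to compute $F_3$. In the same way as above we get
\[
e^{N_1}=C_2^{-2m}C_4^{m^2}\,\frac{r_3(1)}{r_3(0)},\qquad e^{\|U(x)\|^2}=C_3^{-k^2}.
\]
By \eqref{eq:sigma} we have $Q+\|\kappa\|^2=\oint(\log\bar\theta_\sigma-\log\theta_\sigma)\,d\log x_\sigma$, where
\[
x_\sigma=\frac{P(\zeta)}{(\zeta-1)(1-\gamma\zeta)},\qquad P(\zeta)=1+(m-1)\gamma\zeta-m\gamma\zeta^2,\qquad\theta_\sigma=\frac{\zeta+(k-1)\beta}{\zeta-\beta}.
\]
Move the contour inwards for $\log\bar\theta_\sigma$ and outwards for $\log\theta_\sigma$. As $\bar\theta_\sigma=\theta_\sigma$ at the zeros of $P$, we obtain
\[
e^{Q+\|\kappa\|^2}=\frac{P((1-k)\beta)}{P(\beta)\,r_1(1/\gamma)\,r_3(1)} .
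\]
Here $(1-u)(1-v)P(\beta)=1-v-mu$, and $(1-u)(1-v)P((1-k)\beta)$ is the denominator of $C_5$. Hence $e^{24F_3}=C_2^{2m}C_3^{k^2}C_4^{-m^2}C_5$. The corollary follows from Proposition \ref{prop:expanded}, Riemann--Roch and $c_2(S)=12\chi(\CO_S)-K_S^2$, by collecting the terms which contain $K_S$ into $C_6,C_7,C_8$. These are algebraic by Corollary \ref{cor:alg}.
\end{proof}

\end{document}
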